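\documentclass{amsart}
\usepackage[left=3.5cm,right=3.5cm,top=3cm,bottom=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[equation]{Question}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ch}{\operatorname{ch}}

\begin{document}
\title[An Ax--Katz theorem for real algebraic sets]{An Ax--Katz theorem for real algebraic sets via trigonometric loops}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\subseteq\R^N$ be a real algebraic set defined by any number of equations of degree at most $k$. We prove that every map from $X$ to a finite aspherical complex vanishes on rational cohomology above degree $N-\lceil N/k\rceil$. When $k$ is a power of two, this bound is attained for every $N$. For nonsingular complete intersections we obtain a finer bound, governed by the exponent of the Ax--Katz theorem over finite fields. In particular, a compact nonsingular aspherical hypersurface of $\R^N$ has degree at least $N$, and this is sharp when $N$ is a power of two. The proof applies equivariant $K$-theory to spaces of trigonometric loops.
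\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $X\subseteq \R^N$ be the set of common zeros of finitely many real polynomials. We say that $X$ is \emph{defined in degree $k$} if they can all be chosen of degree at most $k$. A connected CW complex is \emph{aspherical} if its universal cover is contractible. We write $T^m=(S^1)^m$.

\subsection{Real varieties of small degree}
By the Nash--Tognoli theorem, every closed smooth manifold is diffeomorphic to a real algebraic set. Deciding which ones occur in a given degree is the higher dimensional form of Hilbert's sixteenth problem; see \cite{LS} for the question of the least degree of a given hypersurface. The basic restriction is the bound of Oleinik, Petrovskii, Thom and Milnor \cite{Mil}: if $X$ is defined in degree $k$, then
\begin{equation}\label{milnor}
\sum_i b_i(X)\leq k(2k-1)^{N-1}.
\end{equation}
When $k$ is small compared with $N$, this says little. The total Betti number of $T^{N-1}$ is $2^{N-1}$, so (\ref{milnor}) leaves open whether tori of all dimensions occur as hypersurfaces of one fixed degree.

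We consider the following problem: what is the largest dimension of a torus, or of any closed orientable aspherical manifold, which is a component of a subset of $\R^N$ defined in degree $k$? We solve it for all $N$ when $k$ is a power of two. For the other values of $k$ we determine the codimension only up to a factor of two. The answer comes from a restriction satisfied by all real algebraic sets, singular or not, compact or not.

\subsection{The case of Fano varieties}
\subsubsection{The theorems of Comessatti and Viterbo}
A smooth projective complete intersection of small degree is a Fano variety, and its real locus is expected to be topologically special; see \cite{Kol}. Comessatti \cite{Com} proved that an orientable component of a real rational surface is a sphere or a torus. In dimension at least three, Viterbo proved that an orientable real component of a Fano complete intersection has no metric of negative sectional curvature (see \cite{Kha}, and \cite{EGH} for uniruled manifolds). This does not exclude tori, and it does not get stronger as the degree decreases.

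\begin{remark}
Aspherical Lagrangian submanifolds have since been studied by means of holomorphic discs, notably by Fukaya \cite{Fuk}, Damian \cite{Dam} and Cieliebak--Mohnke \cite{CM}. For a torus which is a real component of a smooth Fano complete intersection, the degree bounds of Corollary \ref{cor} below can also be deduced from Tonkonog's relation between discs and quantum periods \cite{Ton}, and we make no claim to that special case. We know of no earlier result of this kind for singular sets, or for cohomology classes below the top degree.
\end{remark}

\subsubsection{The theorem of Ax and Katz}
Given positive integers $d_1,\dots,d_r$, set
\begin{equation}\label{kappa}
D:=\max_i d_i\qquad\text{and}\qquad \kappa:=\frac{N-\sum_i d_i}{D}.
\end{equation}
Assume $\kappa>0$. By Ax \cite{Ax} and Katz \cite{Kat}, the number of solutions in $\mathbb F_q^N$ of a system of equations of degrees $d_1,\dots,d_r$ is divisible by $q^{\lceil\kappa\rceil}$. Over $\C$, the same exponent controls the Hodge filtration \cite{ENS}. We show that over $\R$ it controls the part of the cohomology which comes from aspherical spaces.

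\subsection{Main results}
\begin{theorem}\label{main}
Let $N,k\geq1$.
\begin{enumerate}
\item Let $X\subseteq\R^N$ be defined in degree $k$, let $B$ be a finite aspherical complex and let $\varphi:X\to B$ be continuous. Then $\varphi^*:H^j(B,\Q)\to H^j(X,\Q)$ is zero for
$$j>N-\lceil N/k\rceil.$$
\item If $k$ is a power of two, there is a subset of $\R^N$ defined in degree $k$ which is a smooth torus of dimension $N-\lceil N/k\rceil$.
\end{enumerate}
\end{theorem}
Taking for $B$ a torus, one sees that any product of more than $N-\lceil N/k\rceil$ classes of $H^1(X,\Q)$ vanishes.

Theorem \ref{main}(1) follows from a more precise statement on complete intersections. Let $f=(f_1,\dots,f_r):\R^N\to\R^r$ be a polynomial map with $\deg f_i\leq d_i$. A \emph{regular component of type $(d_1,\dots,d_r)$} is a compact connected component of $f^{-1}(0)$ along which $df$ has rank $r$.

\begin{theorem}\label{ci}
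Let $Y\subseteq\R^N$ be a regular component of type $(d_1,\dots,d_r)$, of dimension $m=N-r$.
\begin{enumerate}
\item If $B$ is a finite aspherical complex and $\varphi:Y\to B$ is continuous, then $\varphi^*:H^j(B,\Q)\to H^j(Y,\Q)$ is zero for $j>m-2\kappa$.
\item If $\kappa>0$, the image of the fundamental class of $Y$ in $H_m(\pi_1(Y),\Z)$ is annihilated by $d_1!\cdots d_r!$.
\end{enumerate}
\end{theorem}
Part (2) concerns only the top degree, but it needs no finiteness assumption on the group.

\begin{corollary}\label{cor}
\begin{enumerate}
\item[]
\item For $N\geq 2$, let $\delta(N)$ be the least degree of a polynomial on $\R^N$ whose zero set has an aspherical regular component. Then
$$N\leq\delta(N)\leq 2^{\lceil\log_2N\rceil},$$
and the upper bound is realized by a torus. In particular $\delta(N)=N$ if $N$ is a power of two.
\item Let $F$ be a real component of a smooth real complete intersection in $\mathbb P^n$ of dimension $m$ and degrees $d_1,\dots,d_r\geq2$. Put $\iota=n+1-\sum_i d_i$. Every map from $F$ to a finite aspherical complex is zero on rational cohomology in degrees $j>m-2(\iota-2)/D$. If $F$ is aspherical, then $\iota\leq2$.
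\item A smooth real projective hypersurface of dimension $m\geq 2$ with an aspherical real component has degree at least $m$. Degree $m$ occurs if $m$ is a power of two.
\end{enumerate}
\end{corollary}

\begin{remark}\label{gap}
For a hypersurface of degree $d$ in $\R^N$, Theorem \ref{ci}(1) allows $j\leq N+1-\lceil 2N/d\rceil$. If $d\geq2$ is a power of two, the value $j=N-\lceil2N/d\rceil$ is attained (Example \ref{tube}). For these degrees the theorem is therefore off by at most one.
\end{remark}

Our examples are built by doubling the degree repeatedly, so the following remains open.
\begin{question}
Is the bound of Theorem \ref{main}(1) attained for all $N$ when $k$ is not a power of two? Is $\delta(6)=6$?
\end{question}

\subsection{Strategy}
\subsubsection{Main ideas}
As in Smith theory, we exhibit $Y$ as the fixed locus of a group action and draw conclusions from the simplicity of the ambient space. Here the ambient space is the vector space of $\R^N$-valued trigonometric polynomials of degree at most $e$. The loops contained in $Y$ form a compact subset. A cyclic group $G$ of order $q>eD$ acts by rotation, and its fixed points are the constant loops. Polynomial models of loop spaces are used in a similar way by Givental \cite{Giv}, and for $e=1$ the picture is that of the global Hopf bifurcation of Alexander--Yorke \cite{AY}.

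\subsubsection{Two ways of extending a class}
Suppose that $\varphi^*\alpha$ pairs nontrivially with a class $\beta\in H^{2b}(Y,\Q)$. We represent both classes in $K$-theory and extend them equivariantly to the loops. Since $B$ is aspherical, the first class extends unchanged to those loops which are contractible in $B$. The second is extended by taking a tensor product over $q$ equally spaced points of the loop. This is Atiyah's construction of the Adams operations \cite{At66}, and it multiplies $\beta$ by $q^b$. A related combination of cyclic powers with spaces of curves appears in \cite{BL}.

\subsubsection{Integrality}
The equivariant Thom isomorphism then shows that a certain quotient of products of numbers $1-\zeta^a$, with $\zeta$ a primitive $q$-th root of unity, becomes an algebraic integer after multiplication by $q^b$ and by a fixed integer. This use of characters goes back to Atiyah--Tall \cite{AT} and is familiar from Furuta's work \cite{Fur}. For $q=2^s$ and $e$ as large as possible, the resulting number has $2$-adic valuation $(b-\kappa)s+O(1)$. Letting $s$ tend to infinity gives $b\geq\kappa$.

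\subsection{Organisation of the paper}
Section \ref{notation} sets up notation. Section \ref{loops} introduces the loop spaces, and Section \ref{ktheory} proves the integrality statement. The two parts of Theorem \ref{ci} are proved in Sections \ref{proof1} and \ref{proof2}. Theorem \ref{main} and Corollary \ref{cor} are deduced in Section \ref{proof3}.

\section{Notation and conventions}\label{notation}
\subsection{Regular components}
In Sections \ref{loops} to \ref{proof2}, $Y$ is a regular component of $f^{-1}(0)$ of type $(d_1,\dots,d_r)$, and $D,\kappa$ are as in (\ref{kappa}). The normal bundle of $Y$ is trivial, so $Y$ is a closed orientable manifold. We fix an open tubular neighbourhood $\Omega\subseteq\R^N$ of $Y$ such that $\Omega\cap f^{-1}(0)=Y$, with its retraction $\rho:\Omega\to Y$.

\subsection{Aspherical complexes}\label{aspherical}
Let $B$ be an aspherical CW complex with fundamental group $\pi$. Over a paracompact space, pulling back the universal cover of $B$ gives a bijection between homotopy classes of maps to $B$ and isomorphism classes of principal $\pi$-bundles \cite{Dol}. If $B$ is finite, then $\pi$ has finite cohomological dimension, hence is torsion free.

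\subsection{Representations}
We put $S^1=\R/2\pi\Z$ and denote by $L^a$ the complex line on which $t\in S^1$ acts by $\exp(iat)$. For $q\geq2$, we let $G\subset S^1$ be the subgroup of order $q$, with generator $g=2\pi/q$, and we set $\zeta=\exp(2\pi i/q)$. For $1\leq n<q$ we write
$$\Pi_q(n):=\prod_{a=1}^n(1-\zeta^a).$$
This number is nonzero.

\section{Trigonometric loops}\label{loops}
Throughout this section, $B$ is an aspherical CW complex with fundamental group $\pi$, the map $\varphi:Y\to B$ is continuous, and $e\geq1$ is an integer.

\subsection{Definitions and an example}
Let $\Lambda$ be the real vector space of loops $\gamma:S^1\to\R^N$ of the form
$$\gamma(\theta)=c_0+\sum_{a=1}^e\big(c_a\exp(ia\theta)+\overline{c_a}\exp(-ia\theta)\big),\qquad c_0\in\R^N,\quad c_a\in\C^N.$$
The circle acts by $(t\cdot\gamma)(\theta)=\gamma(\theta+t)$. Since $f_i\circ\gamma$ is a real trigonometric polynomial of degree at most $ed_i$, composition with $f$ is an $S^1$-equivariant polynomial map
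$$\Phi:\Lambda=\R^N\oplus V\longrightarrow\R^r\oplus W,$$
where
\begin{equation}\label{VW}
V=\bigoplus_{a=1}^e(L^a)^{\oplus N}\qquad\text{and}\qquad W=\bigoplus_{i=1}^r\bigoplus_{a=1}^{ed_i}L^a.
\end{equation}
On constant loops one has $\Phi(x,0)=(f(x),0)$. Set
$$U:=\{\gamma\in\Lambda\ :\ \gamma(S^1)\subset\Omega\text{ and }\varphi\circ\rho\circ\gamma\text{ is null-homotopic}\},\qquad Z:=U\cap\Phi^{-1}(0).$$

\begin{lemma}\label{compact}
The set $U$ is open, the set $Z$ is compact, and both are $S^1$-invariant. Moreover $U\cap\R^N=\Omega$ and $Z\cap\R^N=Y$.
\end{lemma}
\begin{proof}
The loops with image in $\Omega$ form an open subset $U'$ of $\Lambda$. Two nearby elements of $U'$ are joined by a linear homotopy inside $\Omega$, so $U$ is open and closed in $U'$. The set $U'\cap\Phi^{-1}(0)$ consists of the elements of $\Lambda$ with image in $Y$. It is closed in $\Lambda$ and bounded for the supremum norm, hence compact, and $Z$ is closed in it. The other assertions are immediate.
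\end{proof}

\begin{example}
Let $Y=B$ be the unit circle of $\R^2=\C$ and let $\varphi$ be the identity. The zeros of $\Phi$ are the loops $z\exp(ia\theta)$ with $|z|=1$ and $|a|\leq e$. Only those with $a=0$ belong to $Z$.
\end{example}

\subsection{Lifting to a covering}
Let $\widetilde\Omega\to\Omega$ be the principal $\pi$-bundle classified by $\varphi\circ\rho$.

\begin{lemma}\label{cover}
There is an $S^1$-equivariant principal $\pi$-bundle $\widetilde U\to U$ whose restriction to $\Omega$ is $\widetilde\Omega$ with the trivial action of $S^1$.
\end{lemma}
\begin{proof}
Let $\widetilde U$ be the space of continuous loops in $\widetilde\Omega$ whose projection belongs to $U$. By the definition of $U$, every lift of an element of $U$ closes up. Evaluation at $0$ thus identifies $\widetilde U$ with the pull-back of $\widetilde\Omega$ under $\gamma\mapsto\gamma(0)$, which is a principal $\pi$-bundle. Rotation of loops acts continuously on $\widetilde U$, commutes with $\pi$ and fixes the constant loops.
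\end{proof}

\begin{lemma}\label{descent}
Assume that $\pi$ is torsion free. For every finite subgroup $G\subset S^1$, there is a $G$-invariant continuous map $\psi:U\to B$ whose restriction to $Y$ is homotopic to $\varphi$.
\end{lemma}
\begin{proof}
Let $\gamma\in U$. Its stabilizer $G_\gamma$ acts on the fibre of $\widetilde U$ over $\gamma$ by automorphisms of a $\pi$-torsor. These automorphisms form a group isomorphic to $\pi$, so the action is trivial.

Choose a ball $O\subset U$ centred at $\gamma$, for an invariant norm, which is disjoint from its translates by $G\setminus G_\gamma$. Then $\widetilde U|_O\simeq O\times\pi$. Since $O$ is connected, $G_\gamma$ acts only on the first factor. It follows that $\widetilde U/G\to U/G$ is a principal $\pi$-bundle.

The space $U/G$ is metrizable, so this bundle is classified by a map $U/G\to B$. Let $\psi$ be the composition of this map with the projection. By Lemma \ref{cover}, the maps $\psi|_Y$ and $\varphi$ classify isomorphic bundles, so they are homotopic.
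\end{proof}

\section{Equivariant \texorpdfstring{$K$}{K}-theory}\label{ktheory}
\subsection{The Thom isomorphism}
For a locally compact $G$-space $S$, let $K_G(S)$ be its equivariant $K$-theory with compact supports. We use the following standard facts; see \cite{Seg,At68}.
\begin{enumerate}
\item[(a)] A bounded complex of $G$-vector bundles on $S$ which is exact outside a compact set defines a class in $K_G(S)$. Such classes can be multiplied by $G$-vector bundles on $S$.
\item[(b)] An invariant open inclusion $i:S'\to S$ induces a map $i_*:K_G(S')\to K_G(S)$, which commutes with restriction to invariant closed subspaces.
\item[(c)] If $A$ is a complex representation of $G$, its Koszul complex is exact outside the origin, and its class $\lambda_A$ is a basis of $K_G(A)$ over the representation ring $R(G)$. The restriction of $\lambda_{A\oplus A'}$ to $A$ is $\lambda_{-1}(A')\lambda_A$, where $\lambda_{-1}(A')=\sum_i(-1)^i\bigwedge^iA'$.
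\end{enumerate}
We also use that, for a finite complex, the Chern character is an isomorphism from $K\otimes\Q$ to the even rational cohomology \cite{AH}. We write $\ch_b$ for its component of degree $2b$.

\subsection{Cyclic powers}
If $G$ acts trivially on $Y$, a $G$-vector bundle on $Y$ decomposes as $\mathcal E=\bigoplus_{a=0}^{q-1}\mathcal E_a\otimes L^a$. We set
$$\ch^g(\mathcal E):=\sum_a\zeta^a\ch(\mathcal E_a)\in H^*(Y,\C).$$
This is additive and multiplicative. The next lemma is Atiyah's description of the Adams operations \cite{At66}.

\begin{lemma}\label{adams}
Let $E$ be a complex vector bundle on $Y$, and let $G$ permute the factors of $E^{\otimes q}$ cyclically. Then $\ch^g(E^{\otimes q})=\sum_bq^b\ch_b(E)$.
\end{lemma}
\begin{proof}
By the splitting principle, we may assume that $E$ is a sum of line bundles $E_1,\dots,E_n$. Then $E^{\otimes q}$ is the sum of the monomials of degree $q$ in the $E_i$, each tensored with the permutation representation on the words which spell it. The generator $g$ fixes only the constant words. Hence $\ch^g(E^{\otimes q})=\sum_i\exp(qc_1(E_i))$, as required.
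\end{proof}

\subsection{An integrality statement}
\begin{proposition}\label{integral}
Assume that $N$ and $r$ are even. Let $B$ be a finite aspherical complex and let $\varphi:Y\to B$ be continuous. Let $e\geq1$ and $q>eD$. For all $\xi\in K(B)$ and $\eta\in K(Y)$, one has
\begin{equation}\label{number}
\frac{\prod_{i=1}^r\Pi_q(ed_i)}{\Pi_q(e)^N}\ \sum_b q^b\int_Y\varphi^*\ch(\xi)\,\ch_b(\eta)\ \in\ \Z[\zeta].
\end{equation}
\end{proposition}
\begin{proof}
Identify $\R^N$ and $\R^r$ with complex vector spaces on which $G$ acts trivially. By Lemma \ref{compact}, the pull-back under $\Phi|_U$ of the Koszul complex of $\R^r\oplus W$ is exact outside the compact set $Z$. It therefore defines a class $\tau\in K_G(U)$. In the same way, the pull-back under $f|_\Omega$ of the Koszul complex of $\R^r$ defines a class $\tau_0\in K(\Omega)$. Since $\Phi(x,0)=(f(x),0)$, we have
\begin{equation}\label{restrict}
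\tau|_\Omega=\lambda_{-1}(W)\,\tau_0.
\end{equation}

Up to sign, $\ch(\lambda_{\R^r})$ is the generator of $H^r_c(\R^r,\Z)$, and likewise for $\R^N$. As $0$ is a regular value of $f|_\Omega$, the class $\ch(\tau_0)$ is Poincar\'e dual to $Y$. For a suitable orientation of $Y$, every vector bundle $E$ on $\Omega$ therefore satisfies
\begin{equation}\label{RR}
i_*(E\cdot\tau_0)=\Big(\int_Y\ch(E)\Big)\lambda_{\R^N}\qquad\text{in }K(\R^N).
\end{equation}

Now let $\mathcal E$ be a $G$-vector bundle on $U$. By (c), there is $\chi\in R(G)$ such that $i_*(\mathcal E\cdot\tau)=\chi\lambda_\Lambda$ in $K_G(\Lambda)$. Restrict this equality to the closed subspace $\R^N\subset\Lambda$. By (b), (c), (\ref{restrict}) and (\ref{RR}), we obtain
$$\lambda_{-1}(W)\sum_{a=0}^{q-1}\Big(\int_Y\ch\big((\mathcal E|_Y)_a\big)\Big)L^a=\lambda_{-1}(V)\,\chi\qquad\text{in }R(G).$$
Take the trace of $g$ on both sides. In view of (\ref{VW}), this gives
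\begin{equation}\label{trace}
\frac{\prod_i\Pi_q(ed_i)}{\Pi_q(e)^N}\int_Y\ch^g(\mathcal E|_Y)=\operatorname{tr}(g,\chi)\in\Z[\zeta].
\end{equation}

The expression (\ref{number}) is additive in $\xi$ and in $\eta$. We may thus assume that they are the classes of vector bundles $E'$ on $B$ and $E$ on $Y$. The group $\pi_1(B)$ is torsion free, so Lemma \ref{descent} provides a map $\psi:U\to B$. Consider the vector bundle on $U$ with fibres
$$\mathcal E_\gamma=E'_{\psi(\gamma)}\otimes\bigotimes_{t\in G}E_{\rho(\gamma(t))}.$$
Replacing $\gamma$ by a translate under $G$ leaves the first factor unchanged and permutes the others cyclically. This makes $\mathcal E$ a $G$-vector bundle. Its restriction to $Y$ is isomorphic to $\varphi^*E'\otimes E^{\otimes q}$, with the trivial action on $\varphi^*E'$. Lemma \ref{adams} now turns (\ref{trace}) into (\ref{number}).
\end{proof}

\section{Proof of Theorem \ref{ci}(1)}\label{proof1}
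Let $\alpha\in H^j(B,\Q)$ be such that $\varphi^*\alpha\neq0$. We have to show that $m-j\geq2\kappa$.

\subsection{Preliminary reductions}\label{reductions}
The product $Y\times Y\subset\R^{2N}$ is a regular component defined by two copies of the equations of $Y$, and the pull-back of $\alpha\times\alpha$ under $\varphi\times\varphi$ is nonzero. Passing to this product doubles $N$, $r$, $m$, $j$ and $\kappa$, and does not change $D$. We may therefore assume that $N$, $r$ and $j$ are even. Write $m-j=2b$.

By Poincar\'e duality, there is $\beta\in H^{2b}(Y,\Q)$ such that
$$I:=\int_Y\varphi^*\alpha\cup\beta\neq0.$$
After multiplying $\alpha$ and $\beta$ by nonzero integers, we can find $\xi\in K(B)$ and $\eta\in K(Y)$ with $\ch(\xi)=\alpha$ and $\ch(\eta)=\beta$. Proposition \ref{integral} then gives
\begin{equation}\label{key}
\frac{\prod_i\Pi_q(ed_i)}{\Pi_q(e)^N}\,q^b\,I\in\Z[\zeta]\qquad\text{whenever } e\geq 1\text{ and }q>eD.
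\end{equation}
The nonzero rational number $I$ depends neither on $e$ nor on $q$.

\subsection{Computation of the valuations}
Let $q=2^s$. Let $v$ be the valuation of $\Q(\zeta)$ above $2$, normalised by $v(2)=1$.

\begin{lemma}\label{valuation}
For $1\leq n<q$, one has $\big|v(\Pi_q(n))-\frac nq\log_2n\big|\leq2$.
\end{lemma}
\begin{proof}
If $\omega$ is a primitive $2^t$-th root of unity with $t\geq1$, then $v(1-\omega)=2^{1-t}$. Hence $v(1-\zeta^a)=2^{v(a)+1}/q$ for $0<a<q$, and
$$v(\Pi_q(n))=\frac{2S}{q},\qquad\text{where } S:=\sum_{a=1}^n2^{v(a)}.$$
Put $\ell=\lfloor\log_2n\rfloor$. From $2^{v(a)}=1+\sum_{i=1}^{v(a)}2^{i-1}$ we get
$$S=n+\sum_{i=1}^\ell2^{i-1}\lfloor n/2^i\rfloor.$$
The $i$-th term of this sum lies between $n/2-2^{i-1}$ and $n/2$, and $\sum_{i=1}^\ell2^{i-1}<n$. Thus $\ell n/2\leq S\leq n+\ell n/2$. It follows that $|S-\frac n2\log_2n|\leq n<q$, which proves the lemma.
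\end{proof}

\subsection{End of the proof}
Take $q=2^s$ with $s$ large, and $e=\lfloor(q-1)/D\rfloor$. For each integer $d$ with $1\leq d\leq D$, we have $ed<q$ and $ed=qd/D+O(1)$. By Lemma \ref{valuation},
$$v(\Pi_q(ed))=\frac dD\,s+O(1)\qquad\text{as }s\to\infty.$$
The number in (\ref{key}) is an algebraic integer, so its valuation is nonnegative:
$$0\leq\frac{\sum_id_i}{D}\,s-\frac ND\,s+bs+O(1)=(b-\kappa)s+O(1).$$
Hence $b\geq\kappa$, that is, $m-j\geq2\kappa$. \qed

\section{Proof of Theorem \ref{ci}(2)}\label{proof2}
In this section we use the whole circle, and Borel cohomology in place of $K$-theory.

\subsection{Notation}
Let $B=K(\pi_1(Y),1)$ and let $\varphi:Y\to B$ classify the universal cover. We apply Section \ref{loops} with $e=1$. Then $\Lambda$ has real dimension $3N$, and $W$ has complex dimension $w:=\sum_id_i$. By assumption $w<N$. If $u\in H^2(BS^1,\Z)$ is the Euler class of $L^1$, the Euler class of $W$ is $d_1!\cdots d_r!\,u^w$.

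By Lemma \ref{cover}, $ES^1\times_{S^1}\widetilde U$ is a principal $\pi_1(Y)$-bundle over $ES^1\times_{S^1}U$. Let $\psi$ be its classifying map. The restriction of $\psi$ to $BS^1\times\Omega$ is homotopic to the projection to $\Omega$ followed by $\varphi\circ\rho$.

\subsection{End of the proof}
Let $\alpha\in H^m(B,\Q/\Z)$, and let $\vartheta$ be the integral equivariant Thom class of $\R^r\oplus W$. Choose an invariant closed ball $\Delta\subset\Lambda$, centred at the origin and containing $Z$. Let $\omega$ be the image of $\psi^*\alpha\cup\Phi^*\vartheta$ under
$$H^{N+2w}_{S^1}(U,U\setminus Z)\simeq H^{N+2w}_{S^1}(\Lambda,\Lambda\setminus Z)\longrightarrow H^{N+2w}_{S^1}(\Lambda,\Lambda\setminus\Delta),$$
where the coefficients are $\Q/\Z$. By the Thom isomorphism, the last group is $H^{2(w-N)}(BS^1,\Q/\Z)=0$. So $\omega=0$.

We now restrict to the constant loops. Over $\Omega$, the class $\Phi^*\vartheta$ is the product of the Thom class of $Y$ and the Euler class of $W$. The restriction of $\omega$ to $\R^N$ is therefore
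$$\pm\, d_1!\cdots d_r!\,\langle\alpha,\varphi_*[Y]\rangle\,u^w\ \in\ H^{N+2w}_{S^1}(\R^N,\R^N\setminus\Delta)\simeq(\Q/\Z)\,u^w.$$
Thus every $\alpha$ vanishes on $d_1!\cdots d_r!\,\varphi_*[Y]$. The group $H^m(B,\Q/\Z)$ equals $\operatorname{Hom}(H_m(B,\Z),\Q/\Z)$, and so separates the elements of $H_m(B,\Z)$. Hence $d_1!\cdots d_r!\,\varphi_*[Y]=0$. \qed

\section{Proof of Theorem \ref{main} and Corollary \ref{cor}}\label{proof3}
\subsection{Arbitrary algebraic sets}
We prove Theorem \ref{main}(1). Let $\alpha\in H^j(B,\Q)$ satisfy $\varphi^*\alpha\neq0$. We may assume $j\geq1$. We first establish the weaker inequality
\begin{equation}\label{weak}
j\leq N-N/k+1,
\end{equation}
by thickening $X$ as in \cite{Mil}.

Let $p_1,\dots,p_n$ be equations for $X$ of degree at most $k$. A real algebraic set is locally contractible \cite[Chapter 9]{BCR}, so $X$ is a retract of an open neighbourhood $O\subseteq\R^N$. We extend $\varphi$ to $O$ by this retraction. Choose a singular cycle $z$ in $X$ on which $\varphi^*\alpha$ is nonzero, and $R>0$ such that $z$ is supported in $\{|x|^2<R\}$. For $\varepsilon>0$ and $t\in[R,R+1]$, set
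$$h:=\sum_ip_i^2+\varepsilon(|x|^2-t)\qquad\text{and}\qquad M:=\{h\leq0\}.$$
The set $M$ is compact and contains the support of $z$. On $M$ one has $|x|^2\leq R+1$ and $\sum_i p_i^2\leq\varepsilon(R+1)$. For $\varepsilon$ small enough, $M$ is therefore contained in $O$ for all $t$. Fix such an $\varepsilon$. By Sard's theorem, we can choose $t$ so that $0$ is a regular value of $h$.

The class $\varphi^*\alpha$ is nonzero on $M$. Since $j\geq 1$, the Mayer--Vietoris sequence of $\R^N=M\cup\{h\geq0\}$ shows that $H^j(M,\Q)\to H^j(\partial M,\Q)$ is injective. So $\varphi^*\alpha$ is nonzero on some connected component of $\partial M$, which is a regular component of type $(2k)$. Theorem \ref{ci}(1) gives
$$j\leq N-1-2\,\frac{N-2k}{2k},$$
and this is (\ref{weak}).

For every $\ell\geq1$, the set $X^\ell\subseteq\R^{\ell N}$ is defined in degree $k$, the complex $B^\ell$ is finite and aspherical, and $\alpha\times\dots\times\alpha$ has nonzero pull-back to $X^\ell$. Applying (\ref{weak}) to $X^\ell$ gives $\ell j\leq\ell(N-N/k)+1$. Letting $\ell$ tend to infinity, we get $j\leq N-N/k$. As $j$ is an integer, $j\leq N-\lceil N/k\rceil$. \qed

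\subsection{Construction of tori}
\begin{lemma}\label{tori}
If $1\leq n\leq2^s$, there is a proper polynomial map $P_n:\R^n\to\R$ of degree at most $2^s$ such that $0$ is a regular value and $P_n^{-1}(0)$ is diffeomorphic to $T^{n-1}$.
\end{lemma}
\begin{proof}
Take $P_1(x)=x$. For $n\geq2$, put $n'=\lfloor n/2\rfloor$ and $n''=\lceil n/2\rceil$. Both lie between $1$ and $2^{s-1}$. By induction, the map
$$\R^{n'}\times\R^{n''}\to\R^2,\qquad(x,y)\mapsto(P_{n'}(x),P_{n''}(y))$$
is proper and has the origin as a regular value. By Ehresmann's theorem, it is a trivial fibration over a small disc, with fibre $T^{n'-1}\times T^{n''-1}$. So, for $\varepsilon>0$ small, the polynomial
$$P_n(x,y):=P_{n'}(x)^2+P_{n''}(y)^2-\varepsilon$$
has $0$ as a regular value, and its zero set is $T^{n'-1}\times T^{n''-1}\times S^1$. It is proper and of degree at most $2^s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
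Let $t=\lceil N/k\rceil$, and write $N=n_1+\dots+n_t$ with $1\leq n_i\leq k$. The polynomials $P_{n_1},\dots,P_{n_t}$, taken in disjoint sets of variables, have degree at most $k$. They define a torus of dimension $N-t$.
\end{proof}

\begin{example}\label{tube}
With the same notation, for $\varepsilon>0$ small the equation $P_{n_1}^2+\dots+P_{n_t}^2=\varepsilon$ defines a nonsingular hypersurface diffeomorphic to $T^{N-t}\times S^{t-1}$. Its degree is at most $d=2k$, and $t=\lceil2N/d\rceil$. This proves the claim of Remark \ref{gap}.
\end{example}

\subsection{Aspherical components}
We finally prove Corollary \ref{cor}.

(1) An aspherical regular component $Y$ of type $(d)$ is itself a finite aspherical complex, and its top rational cohomology is nonzero. Theorem \ref{ci}(1), applied to the identity of $Y$, gives $\kappa\leq0$, that is, $d\geq N$. The upper bound is Lemma \ref{tori}.

(2) Let $Y$ be a connected component of the inverse image of $F$ in the unit sphere of $\R^{n+1}$. By Euler's identity, the gradient of $|x|^2$ is orthogonal along $Y$ to the gradients of the defining forms. So $Y$ is a regular component of type $(2,d_1,\dots,d_r)$, for which $\kappa=(\iota-2)/D$. The covering $Y\to F$ is finite, hence injective on rational cohomology, and the first assertion follows from Theorem \ref{ci}(1). If $F$ is aspherical, then so is $Y$, and $\kappa\leq0$ as in (1).

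(3) A hyperplane of dimension $m\geq2$ is not aspherical. In degree $d\geq2$ we have $\iota=m+2-d$, so $d\geq m$ by (2).

Now let $m\geq2$ be a power of two. By induction on the construction in Lemma \ref{tori}, the polynomial $P_m$ has degree $m$, all its monomials have even degree, and its leading form is positive definite. Hence
$$Q(a,b,x):=(a^2+b^2)^{m/2}\,P_m\Big(\frac{x}{\sqrt{a^2+b^2}}\Big)$$
is a form of degree $m$ in $m+2$ variables, with no nontrivial real zero on $\{a=b=0\}$. Its real zero set in projective space is nonsingular, and is the quotient of $S^1\times P_m^{-1}(0)\simeq T^m$ by a free involution. It is therefore aspherical. A small generic real perturbation of $Q$ defines a smooth hypersurface with diffeomorphic real locus. \qed

\end{document}
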